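\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[cm,headings]{fullpage}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\newcommand{\X}{\mathcal{X}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]

\title{Maximum few-distance sets in high-dimensional Euclidean spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $g(d,s)$ be the largest size of a subset of $\R^d$ with at most $s$ distinct distances. For $s\leq d/2$ the classical bounds place $g(d,s)$ between $\binom{d+1}{s}$ and $\binom{d+s}{s}$, and they differ by a factor of roughly $\exp(s^2/d)$. In this paper we show that on this scale the lower bound is the correct one, by proving that $g(d,s)\leq d^{O(1)}\exp(O(d(s/d)^{11/5}))\binom{d}{s}$. For sets whose squared distances lie in an $s$-term arithmetic progression we determine the maximum size up to a polynomial factor for all $d$ and $s$: it is $\min_{0<z<1}z^{-s}(1+z+z^3+z^6+z^{10}+\cdots)^d$.
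\end{abstract}
\maketitle

\section{Introduction}
Let $d,s\geq1$ be integers, and let $\R^d$ carry the standard inner product $\ip{.}{.}$ and norm $\|.\|$. We call a finite set $\X\subset\R^d$ an $s$-distance set if at most $s$ distances occur between its distinct elements, and we write $g(d,s)$ for the maximum cardinality of such a set. We call $\X$ an \emph{arithmetic} $s$-distance set if these distances, once squared, belong to an arithmetic progression with $s$ terms. The corresponding maximum is $h(d,s)$.

Few values of $g(d,s)$ are known. For $s=2$ see \cite{L} and the recent work \cite{Bu}, as well as \cite{GY} for the spherical case. Sz\"oll\H{o}si and \"Osterg\aa rd \cite{SO} determined $g(4,3)$ and $g(3,4)$, and they found that many of the best configurations in small dimensions are arithmetic, with squared distances $2,4,\dots,2s$. For fixed $d$ and $s\to\infty$ one arrives at the distinct distances problem of Erd\H{o}s, see \cite{GK}, \cite{OAI}, \cite{TYZ}.

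When both parameters grow, the standard estimates are
\begin{equation}\label{classical}
g(d,s)\leq\binom{d+s}{s};\quad\text{and, for $s\leq d$,}\quad g(d,s)\geq\binom{d+1}{s}.
\end{equation}
The upper bound is due to Bannai, Bannai and Stanton \cite{BBS} and to Blokhuis \cite{blok}, and a short proof was given by Petrov and Pohoata \cite{PP}. The lower bound comes from the $(0,1)$-vectors of length $d+1$ and weight $s$. The two bounds have the same order of magnitude as long as $s=O(\sqrt d)$. Beyond this point they drift apart, and for $\sqrt d\leq s=o(d)$ their ratio is $\exp((1+o(1))s^2/d)$.

In this paper we remove the main term of this gap. We prove that, for an absolute constant $C$,
\[
g(d,s)\leq d^{C}\exp\left(C\,\frac{s^2}{d}\Big(\frac sd\Big)^{1/5}\right)\binom ds\qquad\text{whenever } s\leq d/2
\]
(Theorem~\ref{general}). Hence the lower bound in \eqref{classical} is sharp up to a polynomial factor for $s\leq d^{6/11}$, and up to $d^{O(1)}\exp(o(s^2/d))$ for all $s=o(d)$. For arithmetic sets we find the growth rate in every range of the parameters. Put
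\[
\psi(z):=\sum_{k\geq0}z^{k(k+1)/2},\qquad M(d,s):=\min_{0<z<1}z^{-s}\psi(z)^d .
\]
Then $h(d,s)$ equals $M(d,s)$ up to a polynomial factor (Theorem~\ref{arith}). The same method yields an isodiametric inequality for integral lattices in which $\Z^d$ attains equality (Theorem~\ref{iso}). We do not determine the exact exponential rate of $g(d,s)$ for $s$ proportional to $d$, and for fixed $s$ our results do not improve on \eqref{classical}.

The proofs attach a large space of derivatives to every point of $\X$, and compare its dimension with that of a space of polynomials. Derivatives are used in this spirit in the method of multiplicities \cite{DKSS}, and subspaces attached to points appear in the recent bounds for codes discussed in \cite{Barg}. In the arithmetic case we estimate an interpolation determinant, as in \cite{BP}, \cite{Lau}. In the general case we follow \cite{PP} in passing to the vectors annihilated by all polynomials of low degree, and then show by complex analysis that there cannot be many of them.

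The paper is organized as follows. Section~2 describes the constructions, Section~3 treats arithmetic sets, and Section~4, which is independent of the preceding two sections, treats general sets. All implied constants are absolute. Table~\ref{rates} compares the bounds for $s=\sigma d$, where $\mathrm{H}(\sigma):=-\sigma\log\sigma-(1-\sigma)\log(1-\sigma)$.

\begin{table}[htbp]
\begin{tabular}{cccc}
\hline
lower bound in \eqref{classical} & $M(d,s)$ and $h(d,s)$ & Theorem~\ref{general} & upper bound in \eqref{classical}\\
\hline
$\mathrm{H}(\sigma)$ & $\mathrm{H}(\sigma)+\sigma^3+O(\sigma^4)$ & $\mathrm{H}(\sigma)+O(\sigma^{11/5})$ & $\mathrm{H}(\sigma)+\sigma^2+O(\sigma^4)$\\
\hline
\end{tabular}
\caption{The rates $\lim_{d\to\infty}\frac1d\log(\cdot)$ for small $\sigma=s/d$}
\label{rates}
\end{table}

\section{Lattice constructions of few-distance sets}
In this section we consider the integer points of a ball centered at $(1/4,\dots,1/4)$. Essentially the same configurations are known from the study of chromatic numbers with several forbidden distances \cite{GMPR}, and Naslund \cite{Nas} expressed their size through $\psi$. We need a count which is uniform in $d$ and $s$.

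Let $f_0(x):=\sum_ix_i(2x_i-1)$. As $k$ runs through $\Z$, the number $k(2k-1)$ runs once through the triangular numbers. Therefore, for $x,y\in\Z^d$,
\begin{equation}\label{quarter}
f_0(x)+f_0(y)-\|x-y\|^2=\sum_i(x_i+y_i)(x_i+y_i-1)\geq0,\qquad\text{and}\qquad\sum_{x\in\Z^d}z^{f_0(x)}=\psi(z)^d .
\end{equation}
\begin{theorem}\label{lower}
There is a $c>0$ such that for all $d,s\geq1$ some subset of $\Z^d$ with squared distances in $\{2,4,\dots,2s\}$ has at least $cM(d,s)/\sqrt{\min(d,s)}$ elements.
\end{theorem}
\begin{proof}
Let $\mathcal B:=\{x\in\Z^d\colon f_0(x)\leq s\}$, and split it according to the parity of $\sum_ix_i$. By \eqref{quarter} both parts have the required distances, so it suffices to bound $|\mathcal B|\sqrt{\min(d,s)}/M(d,s)$ away from $0$.

Let $z=e^{-\lambda}$ attain the minimum defining $M(d,s)$. Let $Y$ take each triangular value $k$ with probability $z^k/\psi(z)$, and let $S$ be a sum of $d$ independent copies of $Y$. Then
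\[
\mathbb ES=s,\qquad |\mathcal B|=M(d,s)\sum_{k\leq s}z^{s-k}\,\mathbb P(S=k).
\]
Every sequence of pairs $(d,s)$ has a subsequence of one of the following four kinds.

If $d$ is bounded, then $\mathcal B$ contains a box with $\Omega(s^{d/2})$ points, while $M(d,s)\leq e\psi(e^{-1/s})^d=O(s^{d/2})$. If $s$ is bounded and $d\to\infty$, then $|\mathcal B|\geq\binom ds$, while $M(d,s)\leq d^s\psi(1/d)^d=O(d^s)$.

If $s\to\infty$ and $z$ stays away from $1$, then the mean, the variance and the third absolute central moment of $Y$ are of order $z$. So $S$ is asymptotically normal, with variance of order $s$. Since $Y$ takes the values $0$ and $1$ with probabilities of order $1$ and $z$, we also have $|\mathbb Ee^{itS}|\leq e^{-\Omega(st^2)}$ for $|t|\leq\pi$. Fourier inversion and dominated convergence give $\mathbb P(S=s)=\Omega(s^{-1/2})$.

Finally, if $d\to\infty$ and $z\to1$, then $\lambda Y$ converges with all moments to a gamma distribution of shape $1/2$. By the Berry--Esseen theorem $\mathbb P(0\leq\lambda(s-S)\leq C)\geq d^{-1/2}$ for a large constant $C$.
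\end{proof}
\begin{rem}
Since $\log\psi(z)=\log(1+z)+z^3+O(z^4)$, these sets exceed $\binom{d+1}{s}$ by a factor $\exp((1+o(1))s^3/d^2+O(\log d))$ when $s=o(d)$. Thus the exponent $11/5$ in Theorem~\ref{general} cannot be replaced by a number larger than $3$. At the other extreme, $M(d,s)^{2/d}\sim\pi es/d$ as $s/d\to\infty$.
\end{rem}

\section{Arithmetic few-distance sets and their kernel matrices}
In this section we show that Theorem~\ref{lower} is nearly optimal among arithmetic sets. The function $\psi$ enters through Gauss's identity \cite[Corollary~2.10]{And}
\begin{equation}\label{gauss}
\psi(z)=\prod_{k\geq1}\frac{1-z^{2k}}{1-z^{2k-1}}.
\end{equation}
The usual polynomial method sees only the factor $1/(1-z)$. Below, the denominators count polynomials and the numerators count derivatives. This reading of \eqref{gauss} was suggested by the two realizations of the basic representation of affine $\mathfrak{sl}_2$ in \cite{FK} and \cite{LW}, but no representation theory is needed.

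\subsection{Generating the kernel matrices}
Let $r\geq1$, and let $p_1,p_2,\dots$ and $q_1,q_2,\dots$ be vectors of $r$ indeterminates each. Give the coordinates of $p_k$ and $q_k$ the weight $k$, and write $|\alpha|$ for the weight of a monomial $p^\alpha$. For $u,v\in\R^r$ put
\[
p(\tau):=\sum_kp_k\tau^{k-1},\quad q(\tau):=\sum_kq_k\tau^{k-1},\quad a(\tau):=u+(1-\tau)p(\tau),\quad b(\tau):=v+(1-\tau)q(\tau).
\]
With square brackets denoting the extraction of a coefficient, we define a power series in $w$ by
\[
K(u,\alpha;v,\beta):=[p^\alpha q^\beta]\exp\int_0^w\frac{\ip{a(\tau)}{b(\tau)}}{1-\tau}\,d\tau .
\]
We expand it in two ways. First, multiplying out the inner product gives
\begin{equation}\label{first}
K(u,\alpha;v,\beta)=(1-w)^{-\ip uv}R(u,\alpha;v,\beta),\qquad R:=[p^\alpha q^\beta]\exp\int_0^w\big(\ip uq+\ip pv+(1-\tau)\ip pq\big)\,d\tau ,
\end{equation}
and $R$ is a polynomial in $w$ of degree at most $|\alpha|+|\beta|$.

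Second, write $a(\tau)=\sum_ja_j\tau^j$ and $b(\tau)=\sum_jb_j\tau^j$. Give the coordinates of $a_j$ and $b_j$ the height $2j+1$, and write $\|\mm\|$ for the height of a monomial $\mm$ in them. In the exponent, $\ip{a_j}{b_l}$ is multiplied by a series divisible by $w^{j+l+1}$. Hence
\begin{equation}\label{second}
K(u,\alpha;v,\beta)=\sum_{\mm,\mm'}\big([p^\alpha]\mm(a)\big)\,c_{\mm\mm'}(w)\,\big([q^\beta]\mm'(b)\big),\qquad \operatorname{ord}_{w=0}c_{\mm\mm'}\geq\frac{\|\mm\|+\|\mm'\|}2,
\end{equation}
where the series $c_{\mm\mm'}$ do not depend on $u,v,\alpha,\beta$. Let $e_1\leq e_2\leq\cdots$ list the heights of all monomials in the $a_j$. By \eqref{gauss},
\begin{equation}\label{ratio}
\sum_iz^{e_i}=\psi(z)^r\sum_\alpha z^{2|\alpha|}\qquad(0<z<1).
\end{equation}
\begin{lemma}\label{order}
Every determinant $\det[K(u_i,\alpha_i;v_j,\beta_j)]_{i,j=1}^n$ vanishes at $w=0$ to order at least $e_1+\dots+e_n$.
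\end{lemma}
\begin{proof}
Modulo any power of $w$ the sum in \eqref{second} is finite. By the Cauchy--Binet formula the determinant is a linear combination of $n\times n$ minors of $[c_{\mm\mm'}]$. Each of them involves $n$ distinct monomials $\mm$ and $n$ distinct monomials $\mm'$.
\end{proof}
We will also use the bilinear forms $B_0(p,q):=\int_0^1\ip pq\,d\tau$ and $B_1(p,q):=\int_0^1(1-\tau)\ip pq\,d\tau$. Both are positive definite. Taking symmetric powers, we see that every finite principal submatrix of the coefficient matrix of $e^{B_1}$ is positive definite, and that those of $e^{B_1}B_0^j$ are positive semidefinite.

\subsection{Results}
\begin{theorem}\label{iso}
Let $\X\subset\R^d$ satisfy $\ip xy\in\Z$ for all $x,y\in\X$. Let $f\colon\X\to\R$ satisfy $\|x-y\|^2\leq f(x)+f(y)$ for all $x,y\in\X$. Then
\[
\sum_{x\in\X}z^{f(x)}\leq\psi(z)^d\qquad\text{for every }0<z<1,
\]
and equality holds for $\X=\Z^d$, $f=f_0$. In particular, a subset of $\R^d$ with squared distances in $\{2,4,\dots,2s\}$ has at most $M(d,s)$ elements.
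\end{theorem}
\begin{proof}
We may assume that $\X$ is finite and nonempty. Take $r=d$, and list all pairs $(x_i,\alpha_i)$ with $x_i\in\X$ so that the numbers $\phi_i:=f(x_i)+2|\alpha_i|$ are nondecreasing. For $n\geq1$ equation \eqref{first} gives
\[
W(w):=(1-w)^{\sum_{i\leq n}\|x_i\|^2}\det[K(x_i,\alpha_i;x_j,\alpha_j)]_{i,j=1}^n=\sum_{\pi\in\mathfrak S_n}\pm(1-w)^{k_\pi}\prod_{i=1}^nR(x_i,\alpha_i;x_{\pi(i)},\alpha_{\pi(i)}),
\]
where
\[
k_\pi:=\sum_{i\leq n}\big(\|x_i\|^2-\ip{x_i}{x_{\pi(i)}}\big)=\frac12\sum_{i\leq n}\|x_i-x_{\pi(i)}\|^2
\]
is an integer between $0$ and $\sum_{i\leq n}f(x_i)$. So $W$ is a polynomial of degree at most $\phi_1+\dots+\phi_n$.

At $w=1$ only the permutations with $x_{\pi(i)}=x_i$ for all $i$ contribute. Therefore $W(1)$ is a product of principal minors of coefficient matrices of series $e^{\ell(p)}e^{B_1(p,q)}e^{\ell(q)}$, with $\ell$ linear. Multiplication by $e^\ell$ is unitriangular on monomials of bounded weight, so these matrices are positive definite, and $W(1)>0$.

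Lemma~\ref{order} now shows that $e_1+\dots+e_n\leq\phi_1+\dots+\phi_n$ for every $n$. By convexity and summation by parts,
\[
\sum_{i\leq n}(z^{e_i}-z^{\phi_i})\geq\log(1/z)\sum_{i\leq n}z^{\phi_i}(\phi_i-e_i)\geq0 .
\]
Letting $n\to\infty$ and using \eqref{ratio} we obtain the inequality. The case of equality is \eqref{quarter}. For the last statement translate one of the points to the origin, so that all inner products become integers, and take $f\equiv s$.
\end{proof}
Regev and Stephens-Davidowitz \cite{RS} used the classical polynomial method to count short vectors of integral lattices. Theorem~\ref{iso} is a sharp inequality for the related problem in which the diameter is prescribed. Next we allow the progression to start anywhere.
\begin{theorem}\label{arith}
For all $d,s\geq1$ and $0<z<1$ we have $h(d,s)\leq2z^{-s}\psi(z)^{d+2}/(1-z)$. Consequently there are constants $c,C>0$ such that
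\[
\frac{c}{\sqrt{\min(d,s)}}\,M(d,s)\leq h(d,s)\leq C\Big(1+\frac sd\Big)^2M(d,s).
\]
\end{theorem}
\begin{proof}
Let $\X$ be arithmetic. The first bound is at least $2d+4$, so assume $|\X|>2d+4$. After scaling, the matrix $D:=[\|x-y\|^2/2]_{x,y\in\X}$ has its off-diagonal entries in $\{\nu+1,\dots,\nu+s\}$ for some real $\nu>-1$.

We show that $\nu$ is an integer by the argument of Larman, Rogers and Seidel \cite{LRS}. With $J$ the all-one matrix, $\rank(D-\nu J)\leq d+2$. So $\nu$ is an eigenvalue of the integer matrix $D-\nu(J-I)$ with multiplicity greater than $|\X|/2$. It therefore has no other algebraic conjugates, and $\nu\in\{0,1,2,\dots\}$.

Take $r=d+2$ and write $D_{xy}=-\ip{u_x}{v_y}$ with $u_x,v_y\in\R^r$. Fix $m\geq0$, and consider the matrix $Z$ indexed by the pairs $(x,\alpha)$ with $|\alpha|\leq m$, whose entries are
\[
[w^{s+|\alpha|+|\beta|}]\,(1-w)^{-\nu-1}K(u_x,\alpha;v_y,\beta).
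\]
If $x\neq y$, then by \eqref{first} the series is a polynomial of degree less than $s+|\alpha|+|\beta|$, and the entry is $0$. If $x=y$, substitute $p_k/w^k$ and $q_k/w^k$ for $p_k$ and $q_k$. The exponent in the definition of $R$ becomes $\ell(p)+\ell'(q)+B_1+\frac{1-w}wB_0$, with linear forms $\ell,\ell'$ independent of $w$. Extracting the coefficient of $w^s$, we find that the diagonal block is the coefficient matrix of
\[
e^{\ell(p)}e^{\ell'(q)}e^{B_1}\sum_{j=0}^\nu\binom{s+\nu}{s+j}\frac{B_0^j}{j!}.
\]
This is a positive definite matrix multiplied by two unitriangular ones. Hence $Z$ is nonsingular.

We bound its rank as in \cite{CLP}. A term of \eqref{second} contributes to $Z$ only if $\|\mm\|\leq s+2|\alpha|$ or $\|\mm'\|\leq s+2|\beta|$. The terms of the first kind with given $\mm$ and $|\alpha|$ add up to a matrix of rank at most one, and so do the remaining terms with given $\mm'$ and $|\beta|$. Thus
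\[
|\X|\cdot\#\{\alpha\colon|\alpha|\leq m\}\leq2\sum_{k=0}^m\#\{i\colon e_i\leq s+2k\}.
\]
Multiplying by $(1-z^2)z^{2m}$ and summing over $m$ gives $|\X|\sum_\alpha z^{2|\alpha|}\leq2z^{-s}(1-z)^{-1}\sum_iz^{e_i}$. Now \eqref{ratio} yields the first claim.

The value of $z$ which attains $M(d,s)$ satisfies $s/d=z\psi'(z)/\psi(z)=\Omega(z/(1-z))$. Moreover $\psi(z)^2=O(1/(1-z))$. Together with Theorem~\ref{lower} this proves the second claim.
\end{proof}

\section{General few-distance sets}
We now drop every assumption on the distances, so that the determinants of Section~3 are no longer polynomials. From a set which is too large we will extract an exponential sum in two variables with a zero of high order at the origin. Its Laplace transform is a rational function. The zero gives one estimate for the numerator of this function, positive definiteness gives another, and the two are incompatible.

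Until Section~\ref{results} we assume that $s\geq\sqrt d$ and that $z:=s/d$ is smaller than a suitable absolute constant. In particular $s\geq1/z$. The notation $o(\cdot)$ refers to $z\to0$. We put $D(x,x'):=\|x-x'\|^2/2$ and
\[
n:=s+1,\qquad L:=\lfloor dz^2\rfloor\geq1,\qquad T:=50z^{-1/1000},\qquad\Delta:=dz^{11/5},\qquad\delta:=\left\lceil C_1\frac{\Delta+\log d}{\log(1/z)}\right\rceil .
\]
Here $C_1$ is a large constant, chosen before the upper bound on $z$. No implied constant in Sections~\ref{discarding}--\ref{comparing} depends on $C_1$.

\subsection{Discarding large distances}\label{discarding}
\begin{lemma}\label{reduce}
Let $\X_0\subset\R^d$ be an $s$-distance set with $|\X_0|\geq\binom ds$. Then there are a set $\X$ on a sphere centered at the origin of $\R^d$, with $|\X|\geq|\X_0|/(4s)$, and numbers $D_1,\dots,D_n\in[0,T]$, not necessarily distinct and with mean $1$, such that $D(x,x')\in\{D_1,\dots,D_n\}$ for all $x,x'\in\X$.
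\end{lemma}
\begin{proof}
Some sphere about a point of $\X_0$ contains a subset $\X_1$ with at least $|\X_0|/(2s)$ elements. Move its center to the origin. Let $k:=\lceil z^{1/1000}s\rceil$, so that $\binom{d+k}k=e^{o(s)}$. By \eqref{classical} the set $\X_1$ has more than $k$ distances. Let $R$ be the $k$th largest one.

A maximal subset of $\X_1$ with all distances greater than $R$ has at most $\binom{d+k}k$ points. So $\X_1$ splits into at most that many cells, each of diameter at most $2R$. Discard the cells with fewer than $|\X_1|/(2\binom{d+k}k)$ points, and let $\X$ be the union of the others. Then $|\X|\geq|\X_1|/2$, and every remaining cell has at least $e^{-o(s)}d^s/s!$ points.

We claim that any two remaining cells $\mathcal A,\mathcal A'$ contain points at distance at most $R$. If not, then the inner products between them take fewer than $k$ values $t_1,\dots,t_l$. Fix a graded monomial order, and define two families of monomials.

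Let $\mathcal O$ consist of the monomials which are not leading monomials of polynomials vanishing on $\mathcal A$. Then $|\mathcal O|=|\mathcal A|$, and $\mathcal O$ is closed under taking divisors. Every function on a spherical $s$-distance set is a polynomial of degree at most $s$, so the members of $\mathcal O$ have degree at most $s$.

Let $W_j$ be the span of the forms $\ip{\cdot}{x'}^j$ with $x'\in\mathcal A'$, and let $\mathcal O'$ consist of the leading monomials of the nonzero elements of $W_0,\dots,W_s$. The dimension of $W_j$ equals that of the space of forms of degree $j$ restricted to $\mathcal A'$, so $|\mathcal O'|\geq|\mathcal A'|$. Partial derivatives map $W_j$ into $W_{j-1}$, so $\mathcal O'$ is closed under taking divisors as well.

For $j\geq k$ the polynomials $\ip{\cdot}{x'}^{j-l}\prod_i(\ip{\cdot}{x'}-t_i)$ vanish on $\mathcal A$, and their top-degree parts span $W_j$. Hence $\mathcal O\cap\mathcal O'$ contains no monomial of degree $k$ or more.

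Let $\pi_j$ be the density in $\{1,\dots,d\}^j$ of the sequences of distinct indices whose variables have their product in $\mathcal O$. It is nonincreasing in $j$. There are $\binom sj$ monomials of degree at most $s$ with a given support of size $j$. So, with $j_0:=\lceil s/2\rceil$,
\[
|\mathcal O|\leq\sum_{j=0}^s\pi_j\binom sj\frac{d^j}{j!}\leq\frac{d^s}{s!}\sum_{i=0}^s\pi_{s-i}\frac{(zs)^i}{i!}\leq\frac{d^s}{s!}\big(\pi_{j_0}e^{zs}+z^{s/2}e^s\big).
\]
Therefore $\pi_{j_0}\geq e^{-o(s)}$, and the same holds for $\mathcal O'$. By the bounded differences inequality \cite{McD}, if two subsets of $\{1,\dots,d\}^{j_0}$ are at Hamming distance $\lambda$, then one of them has density at most $\exp(-\lambda^2/(2j_0))$. Thus some sequence for $\mathcal O$ agrees with some sequence for $\mathcal O'$ in $j_0-o(s)\geq k$ places. The product of the common variables lies in $\mathcal O\cap\mathcal O'$. This contradiction proves the claim.

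It follows that $\X$ has diameter at most $5R$. List the values of $D$ on $\X_1\times\X_1$, replace those above $25R^2/2$ by $25R^2/2$, and add zeros until the list has $n$ terms. Its mean is at least $kR^2/(2n)$, and $25n/k\leq T$. It remains to rescale.
\end{proof}

\subsection{Extracting an exponential sum}
\begin{lemma}\label{sum}
Let $\X$ be as in Lemma~\ref{reduce}, and assume that
\begin{equation}\label{toolarge}
|\X|\binom{d+L-1}L\geq2z^{-s-2L-\delta}(1-z)^{-d}(1-z^{11/5})^{-d}.
\end{equation}
Then some real linear combination $F(\theta,\gamma)$ of the functions $e^{-D_i\theta}\gamma^l$, $0\leq l\leq L$, has the following properties.
\begin{itemize}
\item[(a)] The Taylor series of $F$ in the variables $\gamma$ and $\theta-\gamma$ contains only terms $\gamma^i(\theta-\gamma)^k$ with $i+\frac{11}5k\geq s+L+\delta$.
\item[(b)] If $\theta>\gamma_0>0$ and $\gamma\in\C$, then $|F(\theta,\gamma)|\leq\max\Big(\frac{|\gamma|}{\gamma_0},\frac{|\theta-\gamma|}{\theta-\gamma_0}\Big)^LF(\theta,\gamma_0)$.
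\item[(c)] $F(2n,n)=1$, and $F(\theta,\gamma_0)\leq2(2-\gamma_0/n)^L$ whenever $0<\gamma_0\leq n$ and $\gamma_0<\theta\leq2n$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $m$ be the left side of \eqref{toolarge}, and let $p,p'$ be vectors of $d$ indeterminates. Consider the $m\times m$ matrix $K(\theta,\gamma)$ indexed by the pairs $(x,\alpha)$, where $x\in\X$ and $p^\alpha$ has degree $L$, with entries
\[
e^{-\theta D(x,x')}\,[p^\alpha p'^{\alpha'}]\exp\big(\sqrt\gamma\ip p{x'}+\sqrt\gamma\ip x{p'}+\ip p{p'}\big).
\]
They are polynomials in $\gamma$ of degree at most $L$. If $R_0$ is the radius of the sphere, then $e^{\theta R_0^2}K$ is the coefficient matrix of $e^\Theta$, where
\begin{align*}
\Theta&=\ip{\sqrt\gamma x+p}{\sqrt\gamma x'+p'}+(\theta-\gamma)\ip x{x'}\\
&=\ip{\sqrt\theta x+\sqrt{\gamma/\theta}\,p}{\sqrt\theta x'+\sqrt{\gamma/\theta}\,p'}+(1-\gamma/\theta)\ip p{p'}.
\end{align*}
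These two expressions give, respectively,
\begin{equation}\label{two}
e^{\theta R_0^2}K(\theta,\gamma)=\sum_{i,k\geq0}\gamma^i(\theta-\gamma)^kZ_{ik},\qquad K(\theta,\gamma)=\sum_{k=0}^L\gamma^{L-k}(\theta-\gamma)^kK_k(\theta)\quad(\theta>0).
\end{equation}
Here $Z_{ik}$ is a positive multiple of the coefficient matrix of $\ip{x+p}{x'+p'}^{L+i}\ip x{x'}^k$. It is therefore a Gram matrix of rank at most $\binom{d+L+i-1}{L+i}\binom{d+k-1}k$. Likewise $K_k(\theta)$ is a positive multiple of the coefficient matrix of $\exp(\ip{\sqrt\theta x+p}{\sqrt\theta x'+p'})\ip p{p'}^k$, and is positive semidefinite. The matrix $K_L(\theta)$ is the tensor product of the Gaussian matrix $[e^{-\theta D(x,x')}]$ with a positive diagonal matrix. So $K(\theta,\gamma)$ is positive definite for $\theta>\gamma>0$.

Let $\mathcal N$ be the common kernel of the $Z_{ik}$ with $i+\frac{11}5k<s+L+\delta$. Its codimension is at most
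\[
z^{-s-2L-\delta}\sum_{i,k}\binom{d+L+i-1}{L+i}\binom{d+k-1}kz^{L+i+11k/5}\leq\frac m2 .
\]
Choose a basis of $\mathcal N$ which is orthonormal for $K_*:=K(2n,n)$, and let $F(\theta,\gamma)$ be the average of $\phi^TK(\theta,\gamma)\phi$ over its elements $\phi$. Then $F(2n,n)=1$. Property (a) survives multiplication by any power series, so it follows from the first formula in \eqref{two}. Property (b) follows from the second.

Let $\theta,\gamma_0$ be as in (c). The second formula in \eqref{two} gives $K(2n,\gamma_0)\preceq(2-\gamma_0/n)^LK_*$. Extending our basis to a $K_*$-orthonormal basis of $\R^m$, we obtain
\[
F(\theta,\gamma_0)\leq\frac2m\tr\big(K_*^{-1}K(\theta,\gamma_0)\big)\leq\frac2m\Big(2-\frac{\gamma_0}n\Big)^L\tr\big(K(2n,\gamma_0)^{-1}K(\theta,\gamma_0)\big).
\]
It remains to show that the last trace is at most $m$. Let $\eta:=(2n-\theta)/2$, and let $\mathcal E$ multiply the entries of a matrix by $e^{-\eta D(x,x')}$. This map is the average of the conjugations by the unitary matrices $\operatorname{diag}(e^{i\sqrt\eta\ip\omega x})$, with $\omega$ a standard Gaussian vector. Put $K':=\mathcal E(K(\theta,\gamma_0))$, so that $K(2n,\gamma_0)=\mathcal E(K')$. Matrix inversion is operator convex, hence $\mathcal E(K')^{-1}\preceq\mathcal E(K'^{-1})$. The trace is therefore at most $\tr(\mathcal E(K'^{-1})K(\theta,\gamma_0))=\tr(K'^{-1}K')=m$.
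\end{proof}

\subsection{Comparing two scales}\label{comparing}
Our aim is to show that no such $F$ exists. Suppose that it does. Put $b_i:=1-D_i$, so that $b_i\leq1$, $|b_i|\leq T$ and $\sum_ib_i=0$. Define
\[
P(u):=\prod_{i=1}^n(u-b_i),\qquad S(u):=\sum_{i=1}^n\frac1{u-b_i},\qquad G(\theta,y):=y^Le^\theta F(\theta,n/y).
\]
The function $G$ is a linear combination of the $e^{b_i\theta}y^l$ with $0\leq l\leq L$. Hence there is a nonzero polynomial $Q$, of degree at most $L$ in $y$, such that
\begin{equation}\label{laplace}
Q(u,y)=P(u)\int_0^\infty e^{-u\theta}G(\theta,y)\,d\theta,\qquad G(\theta,y)=\frac1{2\pi i}\oint e^{u\theta}\frac{Q(u,y)}{P(u)}\,du .
\end{equation}
The first integral may be taken along any path from $0$ which ends in a ray on which all $e^{(b_i-u)\theta}$ decay. The contour in the second surrounds all the $b_i$.

We first translate property (a). The homogeneous part of degree $\nu$ of $e^\theta F$ is $\theta^\nu$ times a polynomial of degree at most $L$ in $\gamma/\theta$. By (a) it is a combination of the functions $\theta^\nu(\gamma/\theta)^{L-k}(1-\gamma/\theta)^k$ with $k\leq L$ and $\nu+\frac65k\geq s+L+\delta$. Such a function contributes $n^{L-k}\theta^{\nu-L+k}(y-n/\theta)^k$ to $G$. Therefore
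\begin{equation}\label{zero}
G(\theta,y)=\sum_{k=0}^LG_k(\theta)\Big(y-\frac n\theta\Big)^k,\qquad\operatorname{ord}_{\theta=0}G_k\geq s+\delta-\frac k5 .
\end{equation}

We measure $Q$ near the line $y=u$. Let $t:=z^{6/5}$, and put
\[
N(r,\tau):=\sup\big\{|Q(u,y)|e^{-\tau|y-u|}\colon u,y\in\C,\ |u-1-t|\leq r\big\}.
\]
In this supremum it suffices to take $|y-u|\leq L/\tau$. Indeed, $\rho^{-L}\max_{|y-u|=\rho}|Q(u,y)|$ is nonincreasing in $\rho$, and $\rho^Le^{-\tau\rho}$ decreases for $\rho\geq L/\tau$. The two scales are
\[
r_0:=z^{9/5},\quad\tau_0:=10L;\qquad r_1:=12T,\quad\tau_1:=\tau_0(r_1/r_0)^{0.21}.
\]
Write $N_1:=N(r_1,\tau_1)$ and $\Lambda:=\tau_1^2T^2/n$. From the definitions,
\begin{equation}\label{sizes}
\tau_1T=O(Lz^{-0.38})=o(n),\qquad\Lambda=O(\Delta z^{0.04}),\qquad nt=O(\Delta),\qquad C_1(1+\Lambda)\leq\delta\leq n/20 .
\end{equation}

\begin{proposition}\label{local}
We have $N(r_0,\tau_0)\leq e^{O(\Delta+\log d)}N_1$.
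\end{proposition}
\begin{proof}
In this proof $B$ denotes quantities of the form $e^{O(\Delta+\log d)}N_1$. We first show that
\begin{equation}\label{bromwich}
|G(\theta,y)|\leq B\,e^{v\theta+\tau_1|y-v|}/P(v)\qquad\text{for }1<v\leq2,\ \theta\geq0,\ y\in\C .
\end{equation}
In the second formula of \eqref{laplace} integrate over the boundary of the half disc $|u-v|\leq10T$, $\re u\leq v$. On it $|e^{u\theta}Q(u,y)|\leq N_1e^{v\theta+\tau_1|y-v|+\tau_1|u-v|}$. On the arc we have $|P(u)|\geq4^nP(v)$, which outweighs $e^{10T\tau_1}$. On the segment $u=v+i\eta$, Jensen's inequality for the convex function $\log(1+\eta^2/x^2)$ of $x>0$ gives
\[
|P(u)|/P(v)\geq(1+\eta^2/v^2)^{n/2}\geq e^{\Omega(n\eta^2/T^2)}.
\]
Since $\tau_1|\eta|-\Omega(n\eta^2/T^2)\leq O(\Lambda)$, this proves \eqref{bromwich}.

Now let $|u-1-t|\leq r_0$ and $|y-u|\leq1/10$. Put $v:=\re u$, $\rho:=|y-1|$ and $\gamma:=n/y$. Then
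\[
t/2\leq v-1\leq2t,\qquad\rho\leq|y-u|+2t\leq0.11,\qquad|\gamma-n|\leq2\rho n .
\]
Also $|P(u)|\leq P(v)(1+4r_0^2/t^2)^{n/2}\leq P(v)e^{2nt}$. By \eqref{laplace} it is thus enough to prove that
\[
P(v)\int_0^\infty e^{-v\theta}|G(\theta,y)|\,d\theta\leq Be^{9L\rho}.
\]
We split the range of integration into three parts.

Let $\theta\leq(1-\rho)n$. Jensen's inequality gives $P(v+\rho)/P(v)\geq(1+\rho/v)^n$. Applying \eqref{bromwich} with $v+\rho$ in place of $v$, we get
\[
P(v)e^{-v\theta}|G(\theta,y)|\leq B\exp\big(n\rho(1-\rho)-n\log(1+\rho/v)+2\tau_1\rho\big)\leq B\exp\big(-n\rho^2/2+2\tau_1\rho+O(nt)\big)\leq B .
\]

Let $(1-\rho)n<\theta\leq2n$, and put $\gamma_0:=(1-4\rho)n$. Then $|\theta-\gamma|\leq\theta-\gamma_0$ and $|\gamma|\geq\gamma_0$. Properties (b) and (c) yield
\[
|G(\theta,y)|\leq2e^\theta\Big(\frac{1+4\rho}{1-4\rho}\Big)^L\leq2e^{\theta+9L\rho}.
\]
Moreover $G(2n,1)=e^{2n}$, so \eqref{bromwich} shows that $P(v)\leq B$. Hence this part contributes at most $Be^{9L\rho}$.

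Finally let $\theta>2n$. Property (b) with $\gamma_0=n$ gives $|G(\theta,y)|\leq e^{3L\rho}G(\theta,1)$. We bound $G(\theta,1)$ by \eqref{bromwich} with $v':=v-(v-1)/n$ in place of $v$. Since $P(v)/P(v')\leq(1-1/n)^{-n}\leq4$ and $1/(v-v')\leq2n/t=d^{O(1)}$, this part contributes at most $Be^{3L\rho}$.
\end{proof}

For the estimate at the large scale we need two elementary inequalities.
\begin{lemma}\label{saddle}
Let $|u|,|u'|\geq10T$ and $|b|\leq T$. Put $\lambda:=u/u'$, $\xi:=(u-b)/(u'-b)$ and $E:=\re(\xi-1)-\log|\xi|$. If $|\lambda|=1$, then $E\leq-|\lambda-1|^2/3$. If $\lambda>0$, then $E\geq(\lambda-1)^2/(4\max(1,\lambda))$.
\end{lemma}
\begin{proof}
We have $\xi=1+(\lambda-1)\kappa$, where $\kappa:=u'/(u'-b)$ satisfies $|\kappa-1|\leq1/9$. Let $|\lambda|=1$. For $\kappa=1$ the value of $E$ is $-|\lambda-1|^2/2$. The derivative of $\xi-1-\log\xi$ with respect to $\kappa$ is $\kappa(\lambda-1)^2/\xi$, whose modulus is at most $\frac{10}7|\lambda-1|^2$. The first claim follows from $-\frac12+\frac{10}{63}<-\frac13$.

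Let $\lambda>0$. Then $E=\int_1^\lambda(x-1)\re(\kappa^2/\xi_x)\,dx$, where $\xi_x:=1+(x-1)\kappa$ lies on the segment from $1$ to $\xi=\lambda(1-b/u)/(1-b/u')$. So $|\xi_x|\leq\frac{11}9\max(1,\lambda)$, $|\kappa|\geq\frac{10}{11}$ and $|\arg(\kappa^2/\xi_x)|\leq4\arcsin\frac1{10}$. Hence $\re(\kappa^2/\xi_x)\geq1/(2\max(1,\lambda))$.
\end{proof}

\begin{proposition}\label{global}
With $A:=3^{20}$ we have $N(Ar_1,A^{0.21}\tau_1)\leq e^{-\delta/2}N_1$.
\end{proposition}
\begin{proof}
For $|u'|\geq10T$ put
\[
H(u',y):=P(u')e^{-u'S(u')}G(S(u'),y)/u',
\]
and write $\xi_j:=(u-b_j)/(u'-b_j)$. By \eqref{laplace},
\[
H(u',y)=\frac1{2\pi i}\oint_{|u|=10T}Q(u,y)\prod_j\frac{e^{\xi_j-1}}{\xi_j}\,\frac{du}{u'} .
\]
If $|u'|=10T$ and $u=\lambda u'$, then by Lemma~\ref{saddle} the function multiplying $du/u'$ has modulus at most
\[
N_1\exp\big(\tau_1|y-u'|+10T\tau_1|\lambda-1|-n|\lambda-1|^2/3\big).
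\]
So $|H(u',y)|\leq n^{-1/2}e^{O(1+\Lambda)}N_1e^{\tau_1|y-u'|}$ on this circle.

Fix $u_0,c\in\C$ with $|u_0|=10T$, and substitute $u'=\zeta^{-5}u_0$ and $y=u'+\zeta c$, where $0<|\zeta|\leq1$. Since $\sum_jb_j=0$, the function $u'-n/S(u')$ vanishes at $u'=\infty$, and so $y-n/S(u')$ vanishes at $\zeta=0$. The factor $P(u')e^{-u'S(u')}/u'$ has a pole of order $5s$ at $\zeta=0$. By \eqref{zero}, $H$ is therefore a holomorphic function of $\zeta$ in the unit disc with a zero of order at least $5\delta$ at the origin. The Schwarz lemma gives
\begin{equation}\label{schwarz}
|H(u',y)|\leq n^{-1/2}e^{O(1+\Lambda)}N_1\,\omega^{-\delta}\exp\big(\tau_1\omega^{1/5}|y-u'|\big),\qquad\omega:=\frac{|u'|}{10T}\geq1 .
\end{equation}

We now return to $Q$. By the maximum principle, applied with $y-u$ fixed, it suffices to consider $|u|=14AT$ and $|y-u|\leq1$. Put $\lambda_1:=1.4A$. In the first formula of \eqref{laplace} we follow the path $\theta=S(u')$, with $u'=u/\lambda$ and $0<\lambda\leq\lambda_1$, and continue from its endpoint $\theta_1$ along the ray $\{x\theta_1\colon x\geq1\}$. On the first piece
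\[
P(u)e^{-u\theta}G(\theta,y)\,d\theta=H(u',y)\prod_j\xi_je^{1-\xi_j}\cdot u'\,d\theta,\qquad|u'\,d\theta|\leq2n\,\frac{d\lambda}\lambda,\qquad|u'S(u')-n|\leq\frac n9 .
\]

For $1/2\leq\lambda\leq2$ we have $e\leq\omega\leq3A$, and $(3A)^{1/5}=A^{0.21}$. By \eqref{schwarz} and Lemma~\ref{saddle} this range contributes at most
\[
e^{O(1+\Lambda)-\delta}N_1e^{A^{0.21}\tau_1|y-u|}\sqrt n\int_{1/2}^2e^{O(\tau_1T|\lambda-1|)-n(\lambda-1)^2/8}\,d\lambda\leq e^{O(1+\Lambda)-\delta}N_1e^{A^{0.21}\tau_1|y-u|}.
\]

The rest of the path is negligible. By \eqref{schwarz} and \eqref{sizes} we have $|H(u',y)|\leq e^{o(n)}N_1$ for $10T\leq|u'|\leq100|u|$. There are three ranges.
\begin{itemize}
\item For $\lambda\in[1/100,1/2]\cup[2,\lambda_1]$, Lemma~\ref{saddle} bounds $|\prod_j\xi_je^{1-\xi_j}|$ by $e^{-n/16}$.
\item For $\lambda<1/100$ we have $|e^{-u\theta}|\leq e^{n/90}$, and the path has length $O(n)$. The function $G(S(u'),y)$ is holomorphic at $u'=\infty$, so it is bounded by its maximum on $|u'|=100|u|$. Thus $|P(u)e^{-u\theta}G|\leq e^{o(n)}80^{-n}e^{10n/9+n/90}N_1\leq e^{-n}N_1$.
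\item On the ray, the second formula of \eqref{laplace} on the circle of radius $10T$ gives $|P(u)G|\leq e^{o(n)}(2\lambda_1)^ne^{10T|\theta|}N_1$. For $\theta=x\theta_1$ we have $\re(u\theta)-10T|\theta|\geq xn(8\lambda_1-10)/9$. So the ray contributes at most $e^{-n}N_1$.
\end{itemize}
Altogether $N(Ar_1,A^{0.21}\tau_1)\leq(e^{O(1+\Lambda)-\delta}+e^{-n/20})N_1$. By \eqref{sizes} this is at most $e^{-\delta/2}N_1$ once $C_1$ is large.
\end{proof}

\begin{proposition}\label{none}
If $C_1$ is large enough, then inequality \eqref{toolarge} is false.
\end{proposition}
\begin{proof}
Otherwise Lemma~\ref{sum} provides $F$, and hence $Q$. Put $\varphi(a):=\log N(r_1e^a,\tau_1e^{0.21a})$ for real $a$. For $|\zeta|\leq1$ and $c\in\C$ the function
\[
a\mapsto e^{-\tau_1|c|}\,Q\big(1+t+r_1e^a\zeta,\ 1+t+r_1e^a\zeta+e^{-0.21a}c\big)
\]
is entire and bounded on vertical strips. The supremum of its modulus over $\zeta$ and $c$ is $e^{\varphi(\re a)}$. By Hadamard's three lines theorem $\varphi$ is convex.

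Proposition~\ref{global} says that $\varphi(\log A)\leq\varphi(0)-\delta/2$. Convexity then gives
\[
\log\frac{N(r_0,\tau_0)}{N_1}=\varphi\Big(-\log\frac{r_1}{r_0}\Big)-\varphi(0)\geq\frac{\delta\log(r_1/r_0)}{2\log A}\geq\frac{C_1(\Delta+\log d)}{2\log A}.
\]
For large $C_1$ this contradicts Proposition~\ref{local}.
\end{proof}

\subsection{Results}\label{results}
We can now prove the main theorem of the paper.
\begin{theorem}\label{general}
There is an absolute constant $C$ such that for all integers $1\leq s\leq d/2$,
\[
\binom{d+1}s\leq g(d,s)\leq d^C\exp\big(Cd(s/d)^{11/5}\big)\binom ds .
\]
\end{theorem}
\begin{proof}
If $s<\sqrt d$, then $\binom{d+s}s\leq e^2\binom ds$. If $z=s/d$ is bounded below by a positive constant, we use $\binom{d+s}s\leq4^d$. In both cases the result follows from \eqref{classical}. So we may adopt the standing assumptions of this section, with $C_1$ fixed by Proposition~\ref{none}.

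Let $\X_0$ be a maximum $s$-distance set, and let $\X$ be given by Lemma~\ref{reduce}. Stirling's formula shows that
\[
z^{2L}\binom{d+L-1}L\geq\frac{L^L}{L!}\geq d^{-O(1)}e^{dz^2}.
\]
Moreover $(1-z)^{-d}(1-z^{11/5})^{-d}=\exp(dz+dz^2/2+O(\Delta))$ and $z^{-\delta}=e^{O(\Delta+\log d)}$. Since \eqref{toolarge} fails,
\[
|\X_0|\leq4s|\X|\leq z^{-s}\exp\big(dz-dz^2/2+O(\Delta+\log d)\big).
\]
On the other hand,
\[
\binom ds\geq\frac{z^{-s}(1-z)^{-(d-s)}}{d+1}=z^{-s}\exp\big(dz-dz^2/2+O(dz^3+\log d)\big).
\]
Comparing the last two formulas completes the proof.
\end{proof}

We have not optimized the exponent $11/5$, and Theorem~\ref{arith} suggests that its true value is $3$. More precisely, we conjecture that $g(d,s)=e^{o(d)}M(d,s)$ whenever $s=O(d)$. This would mean that the lattice balls of Section~2 have the largest exponential growth rate among all few-distance sets, as they do among the arithmetic ones.

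\begin{thebibliography}{99}
\bibitem{And} G.~E. Andrews, \emph{The Theory of Partitions}, Addison-Wesley, 1976.
\bibitem{BBS} E.~Bannai, E.~Bannai, D.~Stanton, An upper bound for the cardinality of an $s$-distance subset in real Euclidean space, II, \emph{Combinatorica} \textbf{3} (1983), 147--152.
\bibitem{Barg} A.~Barg, Comments on the recent improvements of the MRRW bounds, arXiv:2609.01860.
\bibitem{blok} A.~Blokhuis, \emph{Few-Distance Sets}, CWI Tract 7, Amsterdam, 1984.
\bibitem{BP} E.~Bombieri, J.~Pila, The number of integral points on arcs and ovals, \emph{Duke Math. J.} \textbf{59} (1989), 337--357.
\bibitem{Bu} B.~Bu, C.-Y. Lee, Y.-H. Sheng, M.-T. Tsai, H.~Yi, W.-H. Yu, Johnson optimality and uniqueness for distance ratio $1:\sqrt2$, arXiv:2610.40367.
\bibitem{CLP} E.~Croot, V.~F. Lev, P.~P. Pach, Progression-free sets in $\Z_4^n$ are exponentially small, \emph{Ann. of Math.} \textbf{185} (2017), 331--337.
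\bibitem{DKSS} Z.~Dvir, S.~Kopparty, S.~Saraf, M.~Sudan, Extensions to the method of multiplicities, with applications to Kakeya sets and mergers, \emph{SIAM J. Comput.} \textbf{42} (2013), 2305--2328.
\bibitem{FK} I.~B. Frenkel, V.~G. Kac, Basic representations of affine Lie algebras and dual resonance models, \emph{Invent. Math.} \textbf{62} (1980), 23--66.
\bibitem{GY} A.~Glazyrin, W.-H. Yu, Upper bounds for $s$-distance sets and equiangular lines, \emph{Adv. Math.} \textbf{330} (2018), 810--833.
\bibitem{GMPR} E.~S. Gorskaya, I.~M. Mitricheva, V.~Yu. Protasov, A.~M. Raigorodskii, Estimating the chromatic numbers of Euclidean space by convex minimization methods, \emph{Sb. Math.} \textbf{200} (2009), 783--801.
\bibitem{GK} L.~Guth, N.~H. Katz, On the Erd\H{o}s distinct distances problem in the plane, \emph{Ann. of Math.} \textbf{181} (2015), 155--190.
\bibitem{LRS} D.~G. Larman, C.~A. Rogers, J.~J. Seidel, On two-distance sets in Euclidean space, \emph{Bull. London Math. Soc.} \textbf{9} (1977), 261--267.
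\bibitem{Lau} M.~Laurent, Linear forms in two logarithms and interpolation determinants, \emph{Acta Arith.} \textbf{66} (1994), 181--199.
\bibitem{LW} J.~Lepowsky, R.~L. Wilson, Construction of the affine Lie algebra $A_1^{(1)}$, \emph{Comm. Math. Phys.} \textbf{62} (1978), 43--53.
\bibitem{L} P.~Lison\v{e}k, New maximal two-distance sets, \emph{J. Combin. Theory Ser. A} \textbf{77} (1997), 318--338.
\bibitem{McD} C.~McDiarmid, On the method of bounded differences, in: \emph{Surveys in Combinatorics, 1989}, Cambridge University Press, 148--188.
\bibitem{Nas} E.~Naslund, The chromatic number of $\R^n$ with multiple forbidden distances, arXiv:2205.12312.
\bibitem{OAI} OpenAI, The higher-dimensional Erd\H{o}s distinct-distances conjecture, preprint (2026), github.com/openai/math.
\bibitem{PP} F.~Petrov, C.~Pohoata, A remark on sets with few distances in $\R^d$, arXiv:1912.08181.
\bibitem{RS} O.~Regev, N.~Stephens-Davidowitz, A simple proof of a reverse Minkowski theorem for integral lattices, arXiv:2306.03697.
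\bibitem{SO} F.~Sz\"oll\H{o}si, P.~R.~J. \"Osterg\aa rd, Constructions of maximum few-distance sets in Euclidean spaces, arXiv preprint (2018).
\bibitem{TYZ} J.~Tidor, H.-H.~H. Yu, D.~Zakharov, The Erd\H{o}s distinct distances problem in $\R^3$, arXiv:2608.14454.
\end{thebibliography}
\end{document}
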